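\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title{The diameter of leaf spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a singular Riemannian foliation of the unit sphere $S^n$ whose
leaf space has dimension $m$ and no boundary can exist only if $n<2^{m+2}$.
We then extend M\"unzner's diameter bound for isoparametric hypersurfaces to
every codimension $m$, with a constant independent of $n$, whenever the
boundary of the leaf space is empty or has smooth preimage.
\end{abstract}

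\maketitle

\section{Introduction}

Let $\F$ be a singular Riemannian foliation of the unit sphere $S^n$ with
closed connected leaves. Its leaf space $X=S^n/\F$ is an Alexandrov space of
curvature at least $1$, whose dimension $m$ is the codimension of $\F$. We
always assume $m\geq1$. For $m\geq2$, let $\kappa_X$ be the infimum of the
sectional curvatures of the regular part of $X$, so that
$\diam X\leq\pi/\sqrt{\kappa_X}$. The following version of a question of
K.~Grove is raised in~\cite{GLLM}, and its counterpart for $\kappa_X$
in~\cite{GL}:
\begin{quote}\it
Is the diameter of $X$ bounded away from zero, independently of $n$?
\end{quote}

For orbit spaces the answer is known. Gorodski and Lytchak~\cite{GL} proved
that $\kappa_X\leq4$. A universal lower bound for the diameter was found by
Green~\cite{Gr} for finite groups, and by Gorodski, Lange, Lytchak and
Mendes~\cite{GLLM} for all compact groups. These proofs depend on the
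classification of groups and of their representations. They say nothing about
inhomogeneous foliations, which exist in every codimension~\cite{Ra}. For such
foliations, two cases are settled by topology. If $m=1$, then
$\diam X\geq\pi/6$ by M\"unzner's theorem~\cite{Mu}. If all leaves have the
same dimension, then $\F$ is classified~\cite{GG,Wi1,LW}. For singular
foliations with $m\geq2$, the authors of~\cite{GLLM} point out that no bound
was known at all.

We obtain bounds in every codimension. Our main result says that a foliation
of a sphere of large dimension must have boundary in its leaf space.

\begin{thm}\label{main}
If the leaf space $X=S^n/\F$ has dimension $m\geq1$ and no boundary, then
$n<2^{m+2}$.
\end{thm}

No assumption is made on the leaves, on the singular strata or on the
infinitesimal foliations. If $X$ is a manifold, one has $n<2m$ by Browder's
theorem on fibrations of spheres~\cite{Br}. For group actions, a result of the
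same kind follows from Wilking's work on positively curved manifolds of fixed
cohomogeneity~\cite{Wi2}. The hypothesis on the boundary cannot be dropped,
since a hemisphere of curvature $4$ is the leaf space of Clifford foliations
of spheres of arbitrarily large dimension~\cite{Ra}. The diameter, however,
can still be controlled in such cases.

\begin{thm}\label{gap}
There is a universal constant $\epsilon>0$ with the following property. Let
$X=S^n/\F$ have dimension $m\geq1$, and assume that the preimage of
$\partial X$ in $S^n$ is empty or a smooth submanifold. Then
$$\diam X\geq\epsilon\,2^{-m}.$$
In particular, $\kappa_X\leq\pi^2\epsilon^{-2}4^m$ if $m\geq2$.
\end{thm}

For $m=1$ the hypothesis always holds, and the statement is M\"unzner's
theorem up to the value of the constant. The hypothesis also holds for all
Clifford foliations. To put it in context, recall that for representations of
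simple groups the presence of boundary is exceptional~\cite{GKW}.

The proof of Theorem~\ref{main} uses neither representation theory nor
algebraic topology. By~\cite{LR}, the cone over $X$ is a semialgebraic subset
of a real variety $Z$ of dimension $m+1$. If $X$ has no boundary, this subset
meets the other real points of $Z$ only in codimension two. It can therefore
be detected by a quadratic form over the function field of $Z$ which is
unramified in codimension one, and whose signature depends only on $m$. The
pull-back of this form to $\R^{n+1}$ must be constant. On the other hand, it
vanishes on the quadric $x_0^2+\dots+x_n^2=0$, because that quadric lies over
a part of $Z$ which meets the cone over $X$ only at the vertex. Hence $-1$ is
a sum of few squares on the quadric, and a theorem of Pfister bounds $n$.
Theorem~\ref{gap} follows by applying Bernstein's inequality to the volume of
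the leaves. In the presence of boundary we also apply Theorem~\ref{main} at
the soul of $X$, and use M\"unzner's topological theorem.

Several of these ideas have antecedents. Wood~\cite{Wo} used sums of squares
to show that polynomial maps from large spheres to small ones are constant,
and our argument can be seen as a version of his for singular targets. The
detection of real components by unramified forms goes back to
Mah\'e~\cite{Ma} and to Colliot-Th\'el\`ene and Parimala~\cite{CP}. Invariant
functions of bounded trigonometric degree are used to estimate diameters of
orbit spaces in~\cite{CDZ}. The decomposition along the soul is due to Grove
and Searle~\cite{GS}, see also~\cite{Wi2}.

Our results fall short of a complete answer to the question above in two
ways. The constants depend on $m$, and we do not treat boundaries with
singular preimage, such as those of irreducible polar foliations of
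codimension at least two. In particular, we do not decide whether
$\kappa_X\leq4$ holds for all foliations.

\section{Preliminaries}

\subsection{Leaf spaces and strata}\label{strata}
We refer to~\cite{Mo,LT,AR} for the facts recalled here. Put $V=\R^{n+1}$ and
extend $\F$ to $V$ by homotheties. The leaf space $V/\F$ is the cone over $X$,
of dimension
$$q=m+1.$$
A geodesic which is orthogonal to one leaf is orthogonal to all leaves it
meets, and is called horizontal.

The space $X$ is a finite union of strata. Each stratum $Y$ is a Riemannian
manifold, its preimage is a submanifold of $S^n$, and the projection onto $Y$
is a Riemannian submersion. One stratum is open and dense. The points and
leaves over it, and their nonzero multiples in $V$, are called principal.
Principal leaves have dimension $k=n-m$. On a horizontal geodesic through a
principal point, the non-principal points are isolated. The boundary
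$\partial X$ is the closure of the union of the strata of codimension one.

The unit normal sphere of a leaf at one of its points carries an
infinitesimal foliation with closed leaves. The space of directions of $X$ at
the corresponding point $x$ is a finite quotient of the leaf space of this
foliation. If $x\notin\partial X$, then that leaf space has no boundary.

We call a $2$-plane $\Pi\subset V$ \emph{principal} if $\Pi\cap S^n$ is a
horizontal great circle all of whose points are principal.

\begin{lem}\label{planes}
If $X$ has no boundary, then almost every point of $V$ lies in a principal
plane.
\end{lem}

\begin{proof}
The unit horizontal vectors at principal points of $S^n$ form a manifold of
dimension $n+m-1$. Over a stratum of dimension $d$, the unit vectors
orthogonal to the leaves form a manifold of dimension $n+d-1$. The geodesic
flow sweeps out of it a set of dimension at most $n+d$. All non-principal
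strata have $d\leq m-2$, so almost every horizontal great circle avoids them.
\end{proof}

\subsection{Basic polynomials and parallel leaves}\label{basic}
Let $A\subset\R[V]$ be the algebra of basic polynomials, that is, of those
which are constant on the leaves. It contains $r^2=x_0^2+\dots+x_n^2$. We use
two theorems of Lytchak and Radeschi~\cite{LR}. First, the average $[f]$ of a
polynomial $f$ over the leaves is a polynomial, and $\deg[f]\leq\deg f$.
Second, $A$ is finitely generated and separates the leaves.

Let $Z$ be the real affine variety with coordinate ring $A$, and let
$\pi:V\to Z(\R)$ be the natural map. It is proper, since $r^2\in A$. Hence it
induces a homeomorphism of $V/\F$ onto the closed semialgebraic set $\pi(V)$,
which is Zariski dense in $Z$. In particular, $\dim Z=q$.

Let $p\in V$ be a principal point, $L$ its leaf and $H_p$ the normal space of
$L$ at $p$. Every $x\in H_p$ extends uniquely to a normal field $\bar x$ along
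$L$ which projects to a single tangent vector of $V/\F$. We view $\bar x$ as a
map $L\to V$. It depends linearly on $x$, and $\bar p$ is the inclusion. The
tangential part of $d\bar x$ at $p$ is $-S_x$, where $S_x$ denotes the shape
operator. In particular, $S_p=-\mathrm{Id}$.

\begin{lem}\label{parallel}
For every $x\in H_p$, the map $\bar x$ sends $L$ into the leaf $L_x$ through
$x$, and its Jacobian $J(x)$ is constant on $L$. The function $J^2$ is a
homogeneous polynomial of degree $2k$ on $H_p$. If $x$ is principal, then
$\bar x:L\to L_x$ is a diffeomorphism.
\end{lem}

\begin{proof}
For $x$ close to $p$, the map $\bar x$ is the holonomy diffeomorphism of a
Riemannian submersion. Its Jacobian is constant, because the mean curvature
field of the principal leaves is basic~\cite{AR}. Now fix $p'\in L$ and
$g\in A$. The value $g(\bar x(p'))$ and the Gram determinant of $d\bar x$ at
$p'$ are polynomials in $x$, the latter homogeneous of degree $2k$. They are
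independent of $p'$ for $x$ close to $p$, hence for all $x$. Since $A$
separates the leaves, the first two assertions follow.

The segments from $p'$ to $\bar x(p')$ are horizontal and all project to the
same curve. If $x$ is principal, their final velocities therefore project to
one tangent vector of $V/\F$. Thus the map $L_x\to L$ defined by $p\in H_x$ is
inverse to $\bar x$.
\end{proof}

\subsection{A volume estimate}
The next estimate holds for all foliations, with or without boundary. Here $e$
is Euler's number.

\begin{prop}\label{drop}
If $\F$ has a leaf of dimension $k-a$ in $S^n$, where $a\geq1$, then
$$\diam X\geq\frac{a}{ek}.$$
\end{prop}

\begin{proof}
Let $M$ be the supremum of $\vol(L)^2$ over all principal leaves
$L\subset S^n$. The unit sphere of one space $H_p$ meets all leaves, so $M$ is
finite by Lemma~\ref{parallel}.

Let $L'$ be a leaf of dimension $k-a$ and let $p\in S^n$ be principal. Choose
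a unit speed great circle $\gamma$ with $\gamma(0)=p$ which reaches $L'$ at
the time $t_0=d(p,L')\leq\diam X$. Then $\gamma$ lies in $H_p$, and
$$T(t)=\vol(L_p)^2\,J(\gamma(t))^2$$
is a trigonometric polynomial of degree at most $2k$. Except at isolated
times, $T(t)$ is the squared volume of a principal leaf. Hence $0\leq T\leq M$,
and Bernstein's inequality gives $|T^{(2a)}|\leq(2k)^{2a}M$.

The differential of the map $L_p\to L'$ defined by $\gamma(t_0)$ has a kernel
of dimension at least $a$. So the Gram determinant $T$ vanishes to order at
least $2a$ at $t_0$. By Taylor's formula,
$$\vol(L_p)^2=T(0)\leq\frac{(2kt_0)^{2a}}{(2a)!}\,M
\leq\Big(\frac{ek\diam X}{a}\Big)^{2a}M.$$
It remains to take the supremum over $p$.
\end{proof}

\subsection{Factors of basic polynomials}
We need to know that the complexification of $\pi$ does not contract
hypersurfaces to subvarieties of codimension two or more. This is a
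consequence of:

\begin{prop}\label{factors}
Assume that $X$ has no boundary. Then every factor in $\R[V]$ of a nonzero
basic polynomial is basic.
\end{prop}

\begin{proof}
Let $f$ be an irreducible factor of $g\in A$, where $g\neq0$. Let $p$ be a
principal point with $g(p)\neq0$, and let $L$ be its leaf. Then $f$ has no
zero on the connected set $L$, so $f(p)$ and $[f](p)$ are nonzero. We claim
that
\begin{equation}\label{prop}
f(p)\,[f](x)=[f](p)\,f(x)\qquad\text{for all }x\in H_p.
\end{equation}
Indeed, for $p'\in L$ the polynomial $x\mapsto f(\bar x(p'))$ divides the
nonzero polynomial $g|_{H_p}$, by Lemma~\ref{parallel}. The latter has only
finitely many divisors up to scalars, and $L$ is connected. Hence
$f(\bar x(p'))=c(p')f(x)$ for some function $c$ on $L$. Since $\bar x$ has
constant Jacobian, averaging over $L$ shows that $[f](x)$ is a fixed multiple
of $f(x)$ for $x$ close to $p$, and so for all $x\in H_p$. This
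proves~\eqref{prop}.

Choose algebraically independent $b_1,\dots,b_q\in A$. Their gradients are
linearly independent outside a proper algebraic subset of $V$. At principal
points outside this subset they form a basis of the normal space. By
Lemma~\ref{planes}, there is a principal plane $\Pi$ on which $f$ is not
constant, on which $g$ does not vanish identically, and which is not contained
in that subset. Let $z\neq0$ be a zero of $f$ in $\Pi\otimes\C$.

We can choose $p\in\Pi\setminus\{0\}$ such that $g(p)\neq0$, the gradients
$\nabla b_i(p)$ are independent, and the complexified shape operator $S_z$ at
$p$ is invertible. The first two conditions hold on a dense subset of $\Pi$.
If $z$ is a complex multiple of a real vector $w$, then the third one holds
for $p$ close to $w$, since $S_w=-\mathrm{Id}$ at the point $w$. Otherwise,
for any $p$ we have $z=\mu(\lambda p+x)$ with $x\in\Pi$, $\mu\neq0$ and
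$\lambda\notin\R$. Then $S_z=\mu(S_x-\lambda)$ is invertible because $S_x$ is
symmetric.

Consider the polynomial map
$$\Psi:(V\otimes\C)\times\C^q\to V\otimes\C,\qquad
\Psi(p',y)=\sum_iy_i\nabla b_i(p').$$
By~\eqref{prop}, the identity
\begin{equation}\label{psi}
f(p')\,[f](\Psi(p',y))=[f](p')\,f(\Psi(p',y))
\end{equation}
holds for real $y$ and real $p'$ close to $p$. Therefore it holds for all
complex arguments. Write $z=\Psi(p,y)$. At $(p,y)$, the derivatives of $\Psi$
with respect to $y$ span $H_p\otimes\C$. Its derivative in a direction $u$
tangent to the leaf has tangential part $-S_zu$. So $\Psi$ is a submersion at
$(p,y)$. As $f(p)\neq0$, it follows from~\eqref{psi} that $[f]$ vanishes at
all complex zeros of $f$ close to $z$.

Thus $f$ and $[f]$ have a common complex factor. Both are real and $f$ is
irreducible over $\R$, so $f$ divides $[f]$. Since $[f]\neq0$ and
$\deg[f]\leq\deg f$, the two polynomials are proportional. Hence $f\in A$.
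\end{proof}

\begin{cor}\label{ufd}
If $X$ has no boundary, then $A$ is factorial, and its prime elements are the
irreducible polynomials that are basic. In particular, the singular locus of
$Z$ has codimension at least two.
\end{cor}

\subsection{Quadratic forms}\label{forms}
For a field $K$ containing $\R$, let $W(K)$ be the Witt ring of quadratic
forms over $K$, and let $I^j(K)$ be the $j$-th power of the ideal of
even-dimensional forms. Every ordering $\alpha$ of $K$ defines a signature
$\sign_\alpha:W(K)\to\Z$, and $W(\R)=\Z$. We use the following classical
facts, see~\cite{La,EKM}.

\smallskip
(a) \emph{Signatures.} Let $K$ be finitely generated over $\R$, of
transcendence degree $d$. Then an element of $I^{d+1}(K)$ is zero if all its
signatures vanish. This includes the case where $K$ has no ordering. Indeed,
such an element is torsion by Pfister's local-global
principle~\cite[Ch.~VIII]{La}. On the other hand,
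$I^{d+1}(K(\sqrt{-1}))=0$ by the theorem of Tsen and Lang, and this implies
that $I^{d+1}(K)$ is torsion-free~\cite[\S35]{EKM}.

\smallskip
(b) \emph{Residues.} Let $K$ carry a discrete valuation which is trivial on
$\R$, with uniformizer $t$ and residue field $\bar K$. Write $\varphi\in W(K)$
as $\varphi_1+\langle t\rangle\varphi_2$, where $\varphi_1$ and $\varphi_2$
are diagonal forms whose entries are units. Their reductions
$\partial^1\varphi,\partial^2\varphi\in W(\bar K)$ are well defined, and
$\partial^i$ maps $I^{j}(K)$ into $I^{j-1}(\bar K)$ \cite[\S19]{EKM}. By the
theorem of Baer and Krull, every ordering $\beta$ of $\bar K$ lifts to two
orderings $\alpha_\pm$ of $K$ compatible with the valuation, in which $\pm t$
is positive. They satisfy
\begin{equation}\label{sig}
\sign_{\alpha_\pm}\varphi=\sign_\beta\partial^1\varphi
\pm\sign_\beta\partial^2\varphi.
\end{equation}

\smallskip
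(c) \emph{Unramified forms are constant.} If $\varphi\in W(\R(V))$ satisfies
$\partial^2\varphi=0$ at every irreducible polynomial, then
$\varphi\in W(\R)$. In one variable, over any base field $K$, this is part of
Milnor's exact sequence~\cite[Ch.~IX, \S3]{La}. The general case follows by
induction on the number of variables, because $W(K)\to W(K(x))$ is injective.

\smallskip
(d) \emph{The null quadric.} Let $Q$ be the field of fractions of
$\R[V]/(r^2)$, and let $2^j\leq n<2^{j+1}$. By a theorem of Pfister, the least
number of squares in $Q$ with sum $-1$ is $2^j$, and $\langle1\rangle$ has
additive order $2^{j+1}$ in $W(Q)$ \cite[Ch.~XI, \S2]{La}. In particular, this
order is larger than $n$.

\subsection{Semialgebraic sets}\label{semi}
A semialgebraic set $S\subset Z(\R)$ determines a subset $\tilde S$ of the
real spectrum of $A$, given by the same inequalities. This correspondence
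commutes with Boolean operations and with closure, and it is compatible with
polynomial maps. If $\tilde S$ contains an ordering of the residue field at a
prime ideal $\mathfrak p$, then $\dim S\geq\dim A/\mathfrak p$. For all this,
see~\cite[Ch.~7]{BCR}.

We also need the theorem of Br\"ocker and Scheiderer~\cite[\S6.5]{BCR}. It
says that a subset of $Z(\R)$ defined by finitely many simultaneous strict
inequalities can be defined by $q=\dim Z$ strict inequalities.

\section{Main results}

\subsection{Formulation}
We first prove Theorem~\ref{main}. Assume that $X$ has no boundary. Let $K$ be
the field of fractions of $A$, and put $S=\pi(V)\subset Z(\R)$. We will
construct a form over $K$ and compute its pull-back to the null quadric in two
ways.

\subsection{The frontier of the leaf space}\label{frontier}
We claim that the frontier $B$ of $S$ in $Z(\R)$ has dimension at most $q-2$.

Since $S$ is closed, $B$ is contained in $S$. The real smooth points of $Z$
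form a $q$-manifold which is open in $Z(\R)$. The principal part of $V/\F$ is
a $q$-manifold as well, and $\pi$ maps it continuously and injectively into
$Z(\R)$. By invariance of domain, the image of a principal point is an
interior point of $S$, unless it is a singular point of $Z$.

Thus $B$ is contained in the union of the singular locus of $Z$ and the image
of the non-principal points. The first set has dimension at most $q-2$ by
Corollary~\ref{ufd}. Since $X$ has no boundary, the second one is a finite
union of smooth images of manifolds of dimension at most $q-2$. As $B$ is
semialgebraic, the claim follows.

\subsection{A form which detects the leaf space}
Choose finitely many nonzero elements of $A$ whose signs determine whether a
point belongs to $S$. Away from their zeros, $S$ is a disjoint union of sets
defined by simultaneous strict inequalities. By Subsection~\ref{semi}, these
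sets can be written as
$$S_i=\{g_{i1}>0,\dots,g_{iq}>0\},\qquad g_{ij}\in A\setminus\{0\}.$$
We define
$$\varphi=\langle1,1\rangle\otimes\sum_i\,
\langle1,g_{i1}\rangle\otimes\dots\otimes\langle1,g_{iq}\rangle
\ \in\ I^{q+1}(K).$$
The set $S$ differs from the union of the $S_i$ by a set of dimension less
than $q$. Hence, for every ordering $\alpha$ of $K$,
\begin{equation}\label{detect}
\sign_\alpha\varphi=
\begin{cases}
2^{q+1}&\text{if }\alpha\in\tilde S,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{The second residues}\label{second}
Let $f$ be a prime element of $A$. It is a uniformizer of a discrete valuation
of $K$, whose residue field $K_f$ has transcendence degree $q-1$. Both
residues $\partial^1_f\varphi$ and $\partial^2_f\varphi$ lie in $I^q(K_f)$. By
\ref{forms}(a), each of them vanishes as soon as its signatures do.

Let $\beta$ be an ordering of $K_f$ and let $\alpha_\pm$ be its two lifts. In
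the real spectrum of $A$, the point $\beta$ lies in the closure of both
$\alpha_+$ and $\alpha_-$. Suppose that exactly one of these belongs to
$\tilde S$. Then $\beta$ lies in the closure of $\tilde S$ and in the closure
of its complement, so $\beta\in\tilde B$. This forces $\dim B\geq q-1$,
contrary to Subsection~\ref{frontier}.

By~\eqref{detect}, the signatures of $\varphi$ at $\alpha_+$ and $\alpha_-$
therefore agree. Now~\eqref{sig} gives $\sign_\beta\partial^2_f\varphi=0$. We
conclude that
$$\partial^2_f\varphi=0\qquad\text{for every prime element $f$ of $A$.}$$

\subsection{The first residue at the null quadric}\label{first}
We now take $f=r^2$, which is a prime element of $A$ by Corollary~\ref{ufd}.
The set $S\cap\{r^2=0\}$ consists of the single point $\pi(0)$, while
$q-1\geq1$. Hence no ordering $\beta$ of $K_f$ belongs to $\tilde S$. Since
$\tilde S$ is closed, it does not contain the lifts $\alpha_\pm$ either. From
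\eqref{detect} and~\eqref{sig} we see that all signatures of
$\partial^1_f\varphi$ vanish. Therefore
$$\partial^1_{r^2}\,\varphi=0.$$

\subsection{The pull-back is constant}
Let $\varphi'$ be the image of $\varphi$ in $W(\R(V))$, and let $f\in\R[V]$ be
irreducible. If $f$ is not basic, then it divides no nonzero element of $A$,
by Proposition~\ref{factors}. So all entries of $\varphi$ are units at $f$,
and $\partial^2_f\varphi'=0$.

If $f$ is basic, then the $f$-adic valuation of $\R(V)$ extends that of $K$,
with the same uniformizer. So for $i=1,2$ the residue $\partial^i_f\varphi'$
is obtained from $\partial^i_f\varphi$ by extension of scalars. By
Subsection~\ref{second}, we again have $\partial^2_f\varphi'=0$.

It follows from~\ref{forms}(c) that $\varphi'$ is an integer multiple of
$\langle1\rangle$. Every ordering of $\R(V)$ restricts to an ordering of $K$
which belongs to $\tilde S$, because $\pi$ takes values in $S$.
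By~\eqref{detect},
$$\varphi'=2^{q+1}\langle1\rangle.$$

\subsection{The bound on the dimension}
We take the first residue of the last identity at $r^2$. The right-hand side
gives $2^{q+1}\langle1\rangle\in W(Q)$. The left-hand side gives the image of
$\partial^1_{r^2}\varphi$, which is zero by Subsection~\ref{first}. Thus the
additive order of $\langle1\rangle$ in $W(Q)$ is at most $2^{q+1}$. By
\ref{forms}(d),
$$n<2^{q+1}=2^{m+2},$$
and Theorem~\ref{main} is proved.

Applying the theorem to the infinitesimal foliations of
Subsection~\ref{strata}, we obtain a statement which does not require the
boundary to be empty.

\begin{cor}\label{interior}
Let $m\geq2$. Every leaf over a point of $X\setminus\partial X$ has
codimension at most $2^{m+1}$ in $S^n$.
\end{cor}

\begin{proof}
If the leaf has codimension $b$, its infinitesimal foliation is a foliation of
$S^{b-1}$ whose leaf space has dimension $m-1\geq1$ and no boundary. Hence
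$b-1<2^{m+1}$.
\end{proof}

\subsection{The diameter in the absence of boundary}
We turn to Theorem~\ref{gap} and assume first that $\partial X$ is empty. If
some leaf has dimension less than $k$, then Proposition~\ref{drop} and
Theorem~\ref{main} give
$$\diam X\geq\frac1{ek}>\frac1{e\,2^{m+2}}.$$

Otherwise $\F$ is a regular Riemannian foliation. If $k=0$, then $X=S^n$. If
$k>0$, then by~\cite{LW} either $\F$ is the Hopf fibration of $S^{15}$, and
$\diam X=\pi/2$, or the leaves of $\F$ are the orbits of an isometric action.
In the last case $n\geq2$, and the diameter of $X$ is bounded below by the
universal constant of~\cite{GLLM}.

\subsection{The diameter in the presence of boundary}
Assume now that the preimage $\Sigma$ of $\partial X$ is a nonempty
submanifold. If $m=1$, the principal leaves are isoparametric hypersurfaces
and $\diam X\geq\pi/6$ by~\cite{Mu}. So let $m\geq2$.

We recall the argument of~\cite{GS,Wi2}. The distance from $\partial X$ is a
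strictly concave function on $X\setminus\partial X$. It attains its maximum at
a single point $s$, the soul. Let $L$ be the leaf over $s$. By concavity, the
distance from $\Sigma$ has positive derivative along every shortest geodesic
from a point outside $\Sigma\cup L$ to $L$. A partition of unity therefore
yields a vector field on $S^n\setminus(\Sigma\cup L)$ which is gradient-like
for the distance from $\Sigma$, and which is radial near $\Sigma$ and near
$L$. Its flow shows that $S^n$ is the union of the normal disc bundles of
$\Sigma$ and $L$, glued along their common boundary $N$.

Let $b$ be the codimension of $L$. Since $b\geq m\geq2$, the hypersurface $N$
is connected. Hence $\Sigma$ is connected, say of codimension $a+1$. We have
$a\geq1$, because a closed hypersurface of $S^n$ is two-sided. M\"unzner's
topological theorem~\cite{Mu} states that, whenever a connected hypersurface
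divides $S^n$ into two disc bundles of ranks $a+1\geq2$ and $b\geq2$ over
closed manifolds,
$$2(n-1)=g\,(a+b-1)\qquad\text{for some }g\in\{1,2,3,4,6\}.$$
The soul does not lie in $\partial X$, so $b\leq2^{m+1}$ by
Corollary~\ref{interior}. We obtain
$$k<n-1\leq3(a+b-1)\leq3ab\leq3\cdot2^{m+1}a.$$

The preimage of a stratum of codimension one is open in $\Sigma$, so its
leaves have dimension $(n-a-1)-(m-1)=k-a$. Proposition~\ref{drop} now gives
$$\diam X\geq\frac a{ek}>\frac1{3e\,2^{m+1}}.$$

Thus $\diam X\geq\epsilon\,2^{-m}$ in all cases, for a universal $\epsilon>0$.
The bound on $\kappa_X$ follows from the theorem of Bonnet and Myers. This
completes the proof of Theorem~\ref{gap}.

\begin{thebibliography}{GLLM}

\bibitem[AR]{AR} M.~M. Alexandrino and M.~Radeschi, \emph{Isometries between
leaf spaces}, Geom. Dedicata \textbf{174} (2015), 193--201.

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic
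geometry}, Springer, 1998.

\bibitem[Br]{Br} W.~Browder, \emph{Higher torsion in $H$-spaces}, Trans. Amer.
Math. Soc. \textbf{108} (1963), 353--375.

\bibitem[CDZ]{CDZ} Z.~Chen, S.~Deng and H.~Zhang, \emph{A diameter gap for
irreducible compact symmetric spaces of fixed rank}, arXiv:2609.21535.

\bibitem[CP]{CP} J.-L. Colliot-Th\'el\`ene and R.~Parimala, \emph{Real
components of algebraic varieties and \'etale cohomology}, Invent. Math.
\textbf{101} (1990), 81--99.

\bibitem[EKM]{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic
and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem[GKW]{GKW} C.~Gorodski, A.~Kollross and B.~Wilking, \emph{Actions on
positively curved manifolds and boundary in the orbit space}, preprint, 2021.

\bibitem[GLLM]{GLLM} C.~Gorodski, C.~Lange, A.~Lytchak and R.~A.~E. Mendes,
\emph{A diameter gap for quotients of the unit sphere}, J. Eur. Math. Soc.
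\textbf{25} (2023); arXiv:1903.12619.

\bibitem[GL]{GL} C.~Gorodski and A.~Lytchak, \emph{The curvature of orbit
spaces}, arXiv:1602.03933.

\bibitem[Gr]{Gr} B.~Green, \emph{On the width of transitive sets: bounds on
matrix coefficients of finite groups}, Duke Math. J. \textbf{169} (2020),
551--578.

\bibitem[GG]{GG} D.~Gromoll and K.~Grove, \emph{The low-dimensional metric
foliations of Euclidean spheres}, J. Differential Geom. \textbf{28} (1988),
143--156.

\bibitem[GS]{GS} K.~Grove and C.~Searle, \emph{Differential topological
restrictions by curvature and symmetry}, J. Differential Geom. \textbf{47}
(1997), 530--559.

\bibitem[La]{La} T.~Y. Lam, \emph{Introduction to quadratic forms over
fields}, Amer. Math. Soc., 2005.

\bibitem[LR]{LR} A.~Lytchak and M.~Radeschi, \emph{Algebraic nature of
singular Riemannian foliations in spheres}, J. Reine Angew. Math.
\textbf{744} (2018), 265--273.

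\bibitem[LT]{LT} A.~Lytchak and G.~Thorbergsson, \emph{Curvature explosion in
quotients and applications}, J. Differential Geom. \textbf{85} (2010),
117--139.

\bibitem[LW]{LW} A.~Lytchak and B.~Wilking, \emph{Riemannian foliations of
spheres}, Geom. Topol. \textbf{20} (2016), 1257--1274.

\bibitem[Ma]{Ma} L.~Mah\'e, \emph{Signatures et composantes connexes}, Math.
Ann. \textbf{260} (1982), 191--210.

\bibitem[Mo]{Mo} P.~Molino, \emph{Riemannian foliations}, Birkh\"auser, 1988.

\bibitem[Mu]{Mu} H.~F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in
Sph\"aren I, II}, Math. Ann. \textbf{251} (1980), 57--71, and \textbf{256}
(1981), 215--232.

\bibitem[Ra]{Ra} M.~Radeschi, \emph{Clifford algebras and new singular
Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014),
1660--1682.

\bibitem[Wi1]{Wi1} B.~Wilking, \emph{Index parity of closed geodesics and
rigidity of Hopf fibrations}, Invent. Math. \textbf{144} (2001), 281--295.

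\bibitem[Wi2]{Wi2} B.~Wilking, \emph{Positively curved manifolds with
symmetry}, Ann. of Math. (2) \textbf{163} (2006), 607--668.

\bibitem[Wo]{Wo} R.~Wood, \emph{Polynomial maps from spheres to spheres},
Invent. Math. \textbf{5} (1968), 163--168.

\end{thebibliography}

\end{document}
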